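\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Crit}{\mathcal C}
\renewcommand{\epsilon}{\varepsilon}

\title{The Seifert conjecture for smooth steady Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which compact oriented connected 3-manifolds carry a smooth steady solution of the Euler equations, for some metric, with no zero and no closed orbit. They are $T^2\times I$ and the $T^2$-bundles over $S^1$ whose monodromy has trace at least $2$. In particular the Seifert conjecture holds for smooth steady ideal fluids on $S^3$, and every smooth magnetohydrostatic equilibrium in a solid torus has a zero or a closed field line. Earlier results required the Bernoulli function to be constant or real analytic. The proof combines the Denjoy--Schwartz theorem with a result, proved using embedded contact homology, on $C^0$-bounded sequences of contact forms without short Reeb orbits. We also show that on a rational homology sphere a nowhere zero steady solution has at least two closed orbits.
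\end{abstract}

\tableofcontents

\section{Introduction}

In this paper $Y$ is a compact, oriented, connected 3-manifold, possibly with boundary, and all data are of class $C^\infty$. An ideal fluid filling $Y$ is in a steady state when its velocity $X$ is tangent to $\partial Y$ and satisfies
\[
\nabla_XX=-\nabla p,\qquad \operatorname{div}X=0
\]
for a Riemannian metric and a pressure function $p$. Let $\mu$ be the volume form, $\lambda$ the $1$-form dual to $X$, and $B=p+|X|^2/2$ the {\em Bernoulli function}. If $X$ has no zeros, the equations give
\begin{equation}
\label{eqn:euler}
\mathcal L_X\mu=0,\qquad \lambda(X)>0,\qquad \iota_Xd\lambda=-dB.
\end{equation}
We call a vector field $X$ tangent to $\partial Y$ an {\em Euler field\/} if \eqref{eqn:euler} holds for some volume form $\mu$, some $1$-form $\lambda$ and some function $B$.

\begin{example}
The Reeb vector field of a contact form is an Euler field. So is the Reeb vector field of any stable Hamiltonian structure $(\lambda,\omega)$, with $\mu=\lambda\wedge\omega$. Up to reparametrization, the latter are exactly the Euler fields with $B$ constant.
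\end{example}

\begin{example}
The magnetic field of a plasma in equilibrium is divergence free, and its cross product with its curl is a gradient. If it has no zeros and is tangent to the wall, it is an Euler field.
\end{example}

The Seifert conjecture, that every nowhere zero vector field on $S^3$ has a closed orbit, is false for general smooth fields \cite{kup}. Taubes \cite{tw} proved that Reeb fields of contact forms have closed orbits on all closed 3-manifolds. Hutchings and Taubes \cite{ht} extended this to stable Hamiltonian structures on closed 3-manifolds other than $T^2$-bundles over $S^1$; see also Rechtman \cite{rec}. Cardona and Rechtman \cite{cr} studied the exceptions further.

The corresponding question for fluids goes back to Etnyre and Ghrist, who found closed orbits for real analytic steady flows on $S^3$ and on the solid torus \cite{eg1,eg2}. Cieliebak and Volkov \cite{cv} showed that on a closed manifold, an Euler field with real analytic Bernoulli function can be rescaled to the Reeb field of a stable Hamiltonian structure, so that \cite{ht} applies. They also showed that such a rescaling need not exist in the smooth case. Peralta-Salas, Rechtman and Torres de Lizaur \cite{prt} proved that Euler fields cannot be constructed with plugs. As far as we know, the smooth question has remained open, even on $S^3$. Our main result answers it on every $Y$.

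\begin{theorem}
\label{thm:main}
A compact oriented connected 3-manifold $Y$ carries an Euler field with no closed orbit if and only if $Y$ is diffeomorphic to $T^2\times I$, or to a $T^2$-bundle over $S^1$ whose monodromy has trace at least $2$.
\end{theorem}

\begin{corollary}
Let $Y\subset\R^3$ be a compact connected domain with smooth boundary, not diffeomorphic to $T^2\times I$. Then every smooth steady Euler flow or magnetohydrostatic equilibrium in $Y$, tangent to $\partial Y$, has a zero or a closed orbit.
\end{corollary}

The ``if'' part of Theorem~\ref{thm:main} is given by explicit examples. On $T^2\times I$ take an irrational linear flow. For trace $2$, suspend the map $(x,y)\mapsto(x+\theta,y+nx)$ with $\theta$ irrational. For larger trace, write $Y$ as the quotient of $T^2\times\R$ by $(u,v,r)\mapsto(\kappa u,\kappa^{-1}v,r+1)$, where $\kappa>1$ and $u,v$ are linear coordinates along the eigendirections. Put
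\[
X=m(r)\partial_u,\qquad \lambda=\ell(r)\,du,\qquad \mu=du\wedge dv\wedge dr,
\]
where $m,\ell>0$, $m(r+1)=\kappa m(r)$ and $\ell(r+1)=\kappa^{-1}\ell(r)$. If $\ell$ is not monotone, we can choose $m$ so that $\int_0^1m\ell'\,dr=0$. Then \eqref{eqn:euler} holds with $B'=m\ell'$. No orbit closes up, since $\partial_u$ has irrational slope.

Here is the plan for the ``only if'' part. Suppose $X$ has no closed orbit. On the critical set $\Crit$ of $B$, the vorticity equals $fX$ for a function $f$. In the smooth category $\Crit$ need not be stratified, and $f$ is invariant only on $\Crit$. Nevertheless the Denjoy--Schwartz theorem shows that $\Crit$ meets each regular level of $f$ in a union of tori. We cut $Y$ along many such tori and along many regular levels of $B$. On each resulting piece, either $X$ has a cross section, or the piece is foliated by regular tori, or the vorticity is proportional to the Reeb field of a contact form.

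The last case is the difficult one, because the vorticity may have infinitely many closed orbits although $X$ has none. We remove those of period at most $k$ by multiplying the contact form by a function. We can bound these functions uniformly in $k$, but not their higher derivatives. The next theorem shows that this is enough.

To state it, recall that by Denjoy's theorem a smooth flow on $T^2$ without zeros or closed orbits is minimal and uniquely ergodic. Its asymptotic cycle spans a ray of irrational slope in $H_1(T^2;\R)$, which we call its {\em direction}.

\begin{theorem}
\label{thm:short}
Let $N$ be a compact connected 3-manifold, and let $\lambda_1,\lambda_2,\ldots$ be contact forms on $N$ whose Reeb fields are tangent to $\partial N$. Suppose that:
\begin{description}
\item{(i)} $\lambda_k=e^{G_k}\lambda_1$, where $\sup_k\|G_k\|_{C^0}<\infty$ and each $G_k$ is locally constant near $\partial N$.
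\item{(ii)} $\lambda_k$ has no Reeb orbit of period at most $k$.
\end{description}
Then $N$ is diffeomorphic to $T^2\times I$, and the Reeb flows on the two boundary tori have the same direction in $H_1(N;\R)$.
\end{theorem}

To prove this we fill in each boundary torus with a solid torus whose core is an elliptic orbit. The $C^0$ bound implies that these cores account for all of the embedded contact homology (ECH) of the closed manifold. Counting generators shows that there are two of them, and the $U$ map provides a holomorphic cylinder between them.

Several ideas here come from \cite{ht}: cutting along tori and filling them in, using the Green's operator where the vorticity is small, counting generators, and finding a cylinder by averaging the index $J_0$. The use of the ECH Weyl law to find curves of small action comes from Cristofaro-Gardiner, Hutchings and Pomerleano \cite{chp}.

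Because Theorem~\ref{thm:main} allows boundary, it also gives a multiplicity result.

\begin{theorem}
\label{thm:two}
Every Euler field on a rational homology 3-sphere has at least two closed orbits.
\end{theorem}

Irrational ellipsoids show that this bound is sharp. We do not know whether the number must be two or infinite, as it is for contact forms on these manifolds \cite{chhl}. Our argument also does not treat geodesible flows without an invariant volume.

\paragraph{The rest of the paper.} We collect facts about ECH in \S\ref{sec:ech} and prove Theorem~\ref{thm:short} in \S\ref{sec:short}. In \S\ref{sec:structure} we study the level sets of the Bernoulli function. Theorems~\ref{thm:main} and~\ref{thm:two} are proved in \S\ref{sec:proof}.

\section{Review of embedded contact homology}
\label{sec:ech}

In this section $(M,\xi)$ is a closed connected contact 3-manifold, and $\lambda$ is a nondegenerate contact form for $\xi$. We use $\Z/2$ coefficients and a generic almost complex structure on $\R\times M$. Definitions can be found in \cite[\S2]{ht}.

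\subsection{The action filtration}

The ECH chain complex is generated by finite products $\prod\gamma_i^{m_i}$ of distinct embedded Reeb orbits, with $m_i=1$ when $\gamma_i$ is hyperbolic. The {\em action\/} of a generator is $\sum m_i\int_{\gamma_i}\lambda$. The differential and the chain map $U$ both decrease the action. The differential changes the parity of the number of positive hyperbolic orbits in a generator.

The homology splits according to the class $\Gamma=\sum m_i[\gamma_i]\in H_1(M)$. By Taubes's isomorphism with Seiberg--Witten Floer cohomology \cite{iso}, the summands $ECH(\xi,\Gamma)$ and the action of $U$ on them do not depend on $\lambda$.

Let $ECH^L(\lambda)$ be the homology of the subcomplex spanned by generators of action less than $L$. It is finite dimensional, and ECH is the direct limit of these groups under the maps induced by inclusion.

\begin{proposition}
\label{prop:compare}
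Let $\lambda,\lambda'$ be nondegenerate contact forms for $\xi$ with $c^{-1}<\lambda'/\lambda<c$. Then there are maps
\[
ECH^L(\lambda)\longrightarrow ECH^{cL}(\lambda')\longrightarrow ECH^{c^2L}(\lambda)
\]
which commute with the maps induced by inclusion, and whose composition is induced by inclusion.
\end{proposition}

These are the exact cobordism maps of \cite[Thm.\ 1.9]{chord}, for regions between graphs in the symplectization, composed with the scaling isomorphisms.

\subsection{Input from Seiberg--Witten theory}

\begin{proposition}
\label{prop:sw}
The group $ECH(\xi,\Gamma)$ is nonzero for only finitely many $\Gamma$. There exists $\Gamma$ such that $c_1(\xi)+2\operatorname{PD}(\Gamma)$ is torsion, and for every such $\Gamma$ the following hold.
\begin{description}
\item{(a)} The group $ECH(\xi,\Gamma)$ is relatively $\Z$-graded. It is finite dimensional in each degree and zero in low degrees, and $U$ is an isomorphism in high degrees. If $b_1(M)=0$, it has dimension at most one in each high degree.
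\item{(b)} There are nonzero classes $\sigma_0,\sigma_1,\ldots$ in $ECH(\xi,\Gamma)$ with $U\sigma_{j+1}=\sigma_j$ and the following property. For each contact form $\lambda_+$ for $\xi$ there is a constant $c_0$ such that, for every nondegenerate $\lambda\le\lambda_+$ and every $j\ge1$, the class $\sigma_j$ is represented by a sum of generators for $\lambda$ of action at most $c_0\sqrt j$.
\end{description}
\end{proposition}

The action bound follows from the Weyl law \cite[Thm.\ 1.3]{chr} and the monotonicity of spectral invariants. The rest follows from \cite{iso,km}; see \cite[Props.\ 2.7, 2.8]{ht} and \cite[Lem.\ A.1]{chp}. Note that by (a), the dimension in each degree is bounded independently of the degree.

\subsection{The indices $I$ and $J_0$}

Suppose that $c_1(\xi)$ is torsion, and let $\gamma_1,\ldots,\gamma_n$ be embedded elliptic orbits with torsion homology classes. Trivialize $\xi$ over them, and let $\theta_i$ denote their rotation numbers, which are irrational. Write $\gamma^m=\prod\gamma_i^{m_i}$.

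To each nullhomologous $\gamma^m$ are associated integers $I(m)$ and $J_0(m)$. A holomorphic curve $C$ from $\gamma^m$ to $\gamma^{m'}$ has ECH index $I(C)=I(m)-I(m')$, and has $J_0(C)=J_0(m)-J_0(m')$. The formulas in \cite[\S\S3.3, 4.2, 4.7]{ht} show that $I(m)$ and $J_0(m)$ depend only on $m$, $\xi$, the framed link and the $\theta_i$, and that
\begin{equation}
\label{eqn:index}
I(m)=Q(m)+O(|m|),\qquad J_0(m)=I(m)+O(|m|),
\end{equation}
where
\[
Q(m)=\sum_i\phi_im_i^2+\sum_{i\ne j}\ell_{ij}m_im_j.
\]
Here $\ell_{ij}$ is the rational linking number of $\gamma_i$ and $\gamma_j$, and $\phi_i$ is the rotation number of $\gamma_i$ relative to its rational Seifert framing.

\subsection{The curves counted by $U$}

We call a curve counted by the chain map $U$ a {\em $U$-curve}. It has $I=2$. It decomposes as $C=C_0\sqcup C_1$, where $C_0$ covers a union of $\R$-invariant cylinders and $C_1$ is connected, embedded and not $\R$-invariant \cite[Lems.\ 2.5, 2.6]{ht}.

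\begin{proposition}[{\cite[Lems.\ 3.1, 3.3, 3.5]{ht}}]
\label{prop:curves}
Let $C=C_0\sqcup C_1$ be a $U$-curve.
\begin{description}
\item{(a)} For each irrational $\theta$ there is a set $E_\theta$ of positive integers, of density zero and depending only on $\theta$, which contains the multiplicity of every end of $C_1$ at an elliptic orbit with rotation number $\theta$.
\item{(b)} $J_0(C)\ge-1$.
\item{(c)} Suppose $C$ goes from $\gamma_1^{m_1}\gamma_2^{m_2}$ to $\gamma_1^{m_1'}\gamma_2^{m_2'}$, with all four exponents positive. Let $e_i$ be the number of ends of $C_1$ at $\gamma_i$, plus $1$ if $C_0$ contains $\R\times\gamma_i$. Then
\[
J_0(C)\ge 2\operatorname{genus}(C_1)-6+2(e_1+e_2).
\]
\end{description}
\end{proposition}

The next lemma is the argument of \cite[\S4.6]{ht}, carried out below a given action.

\begin{lemma}
\label{lem:foliate}
Suppose that $\gamma_1,\gamma_2$ are elliptic and are the only embedded orbits of action less than $L$. Let $C$ be a $U$-curve between generators of action less than $L$. Assume that $C_1$ is a cylinder with one end at each $\gamma_i$, and that $\int_{C_1}d\lambda$ is less than the action of each $\gamma_i$. Then the exterior of $\gamma_1\cup\gamma_2$ is diffeomorphic to $T^2\times I$.
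\end{lemma}

\begin{proof}
The area bound forces one end to be positive and one negative. Let $\mathcal M$ be the component of the moduli space containing $C_1$. A holomorphic building that is a limit of curves in $\mathcal M$, in the sense of \cite{behwz}, contains no plane, again by the area bound. So it is a chain of cylinders between covers of $\gamma_1$ and $\gamma_2$. Each nontrivial level has ECH index which is even, and positive by \cite[Lem.\ 2.5]{ht}. Hence there is just one level, and by the same lemma it is embedded. Thus $\mathcal M/\R$ is compact, and so is a circle.

By \cite[Prop.\ 3.4(a)]{ht}, the curves in $\mathcal M$ project to embedded surfaces which foliate a subset of $M$. These surfaces are transverse to the Reeb field. None of them meets $\gamma_i$, for it would then cross its own end at $\gamma_i$. Their union is open and closed in $M\setminus(\gamma_1\cup\gamma_2)$, so it is the whole complement. By the asymptotic formulas for the ends, each surface meets the boundary of a thin tube around $\gamma_i$ transversely in one circle. The exterior is therefore an orientable annulus bundle over $S^1$ with two boundary components.
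\end{proof}

\section{Contact forms without short Reeb orbits}
\label{sec:short}

This section contains the proof of Theorem~\ref{thm:short}. Let $\xi=\ker\lambda_1$, and let $R$ be the Reeb field of $\lambda_1$.

\subsection{Straightening near the boundary}

Let $S$ be a boundary component of $N$. It is a torus, and by (i) and (ii) the flow of $R$ on it has no closed orbit. The form $\alpha=\lambda_1|_S$ is closed and nowhere zero, hence linear in suitable coordinates on $S$. Choose a linear form $\beta$, independent of $\alpha$, which annihilates the direction of $R|_S$. Since this direction is irrational,
\begin{equation}
\label{eqn:irr}
\beta(a)\neq0\quad\mbox{for every nonzero }a\in H_1(S;\Z).
\end{equation}
Locally write $\alpha=dt$ and $\beta=dx$.

Build a collar of $S$ using the flow of a vector field in $\xi$ transverse to $S$. There $\lambda_1$ is a positive multiple of $\alpha+y\beta$, for a function $y$ vanishing on $S$. By the contact condition, $y$ can serve as the collar coordinate. Changing the sign of $\beta$ if necessary, we have $y\ge0$. Put $\lambda_S=\alpha+y\beta$.

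\begin{lemma}
\label{lem:straighten}
We can modify the forms $\lambda_k$, preserving their kernel, the uniform bound on their ratios, and condition (ii), so that each is a constant multiple of $\lambda_S$ near each boundary component $S$.
\end{lemma}

\begin{proof}
Fix $k$ and $S$. We work in a collar on which $\lambda_k=c\lambda_1$ for a constant $c$, and we set $L=k/c$. To a function $H$ associate the vector field
\begin{equation}
\label{eqn:XH}
X_H=(H-yH_y)\,\partial_t+H_y\,\partial_x+(yH_t-H_x)\,\partial_y.
\end{equation}
It satisfies $\mathcal L_{X_H}\lambda_S=H_t\lambda_S$, and if $H>0$ it is the Reeb field of $\lambda_S/H$. By \eqref{eqn:irr}, there is $\epsilon\in(0,1)$ such that no integral class $a$ has both $0<\alpha(a)\le2L$ and $|\beta(a)|\le3\epsilon L$.

{\em Step 1.\/} We first make the boundary flow almost linear. Let $\beta'$ be the average of the pullbacks of $\beta$ by the flow of $R|_S$ over a long time interval. By unique ergodicity, we can arrange that $|\beta'(R)|<\epsilon$. The flow preserves $\alpha$ and the orientation of $S$, so $\beta'=\beta+du$ with $1+u_x>0$. Integrating the vector fields $v_\tau\partial_x$, where $v_\tau=-u/(1+\tau u_x)$ and $0\le\tau\le1$, gives a diffeomorphism $\psi$ of $S$ with $\psi^*\alpha=\alpha$ and $\psi^*\beta'=\beta$.

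Let $\chi:[0,\infty)\to[0,1]$ equal $1$ near $0$ and $0$ on $[1,\infty)$, with $|\chi'|\le2$. The functions $y\chi(y/\delta)v_\tau$ generate, via \eqref{eqn:XH}, a contactomorphism $\Psi$ of $N$ which extends $\psi$ and is supported in $\{y\le\delta\}$. Their $t$-derivatives vanish on $S$ and are $O(\delta)$, and $\lambda_1/\lambda_S=1+O(y)$. So $\Psi^*\lambda_k/\lambda_k$ equals $1$ on $S$ and tends to $1$ uniformly as $\delta\to0$. Fix $\delta$ so that this ratio lies in $[1/2,2]$.

The form $\Psi^*\lambda_k$ still satisfies (ii). Near $S$ it equals $c\lambda_S/H$, where along $S$ we have $H=1$ and $H_y=\beta'(R)\circ\psi$.

{\em Step 2.\/} Choose $\delta_1<1/8$ such that $|H_y|\le\epsilon$ for $y\le\delta_1$. For $\delta_2<\delta_1$, replace $H$ by
\[
\widetilde H=1+(1-\chi(y/\delta_2))(H-1).
\]
On $\{y\le\delta_1\}$, the $\partial_x$ component of $X_{\widetilde H}$ has size at most $3\epsilon$, and the $\partial_t$ component lies in $[1/2,2]$. The $\partial_y$ component is $O(y)$, uniformly in $\delta_2$. Hence if $\delta_2$ is small, a closed orbit of period at most $L$ which meets $\{y\le\delta_2\}$ stays in $\{y\le\delta_1\}$. Its homology class then contradicts the choice of $\epsilon$. Every other closed orbit of the modified form is an orbit of $\Psi^*\lambda_k$. So (ii) still holds.
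\end{proof}

\subsection{Filling in the boundary}

For each $S$, choose $y_0<0$ such that $\alpha+y_0\beta$ is a multiple of an integral class. In suitable linear coordinates $x_1,x_2\in\R/\Z$ on $S$,
\[
\lambda_S=b_0\,dx_2+(y-y_0)(b_1\,dx_1+b_2\,dx_2),
\]
where $b_0>0$, $b_1\ne0$ and $b_2/b_1$ is irrational. Attach $S\times[y_0,0]$ to $N$ and collapse the $x_1$-circles at $y=y_0$, using $\sqrt{y-y_0}$ as the radial coordinate. This fills in $S$ with a solid torus on which $\lambda_S$ is a smooth contact form. Its only embedded Reeb orbit is the core, which is elliptic with irrational rotation number.

Each $\lambda_k$ extends over the solid tori by constant multiples of the forms $\lambda_S$. We obtain a closed connected contact manifold $(M,\xi)$ containing cores $\gamma_1,\ldots,\gamma_n$, where $n\ge0$ is the number of boundary components of $N$. Perturb $\lambda_k$ slightly to make it nondegenerate, without changing its jet along the cores. Since the orbits of action at most $k$ were already nondegenerate, this creates no new orbit of action less than $k$.

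Thus there is a constant $c>1$ such that for every $k$:
\begin{itemize}
\item $c^{-1}<\lambda_k/\lambda_1<c$.
\item $\gamma_i$ is an elliptic orbit of $\lambda_k$, with action $a_i(k)\in[c^{-1},c]$ and with rotation number $\theta_i$ independent of $k$.
\item Every orbit of $\lambda_k$ of action less than $k$ covers some $\gamma_i$.
\end{itemize}
In particular, for $L\le k$ the differential vanishes below action $L$, and the generators $\gamma^m$ of action less than $L$ form a basis of $ECH^L(\lambda_k)$.

\subsection{Proof that there are at most two boundary components}

\begin{lemma}
\label{lem:inject}
For each $L$, if $k$ is sufficiently large then the map from $ECH^L(\lambda_k)$ to $\bigoplus_\Gamma ECH(\xi,\Gamma)$ is injective.
\end{lemma}

\begin{proof}
Since $ECH^{cL}(\lambda_1)$ is finite dimensional, there is $L'\ge cL$ such that each of its elements that vanishes in the direct limit already vanishes in $ECH^{L'}(\lambda_1)$. Let $k>cL'$, and suppose that $x\in ECH^L(\lambda_k)$ vanishes in the direct limit. By Proposition~\ref{prop:compare} so does its image in $ECH^{cL}(\lambda_1)$, which therefore vanishes in $ECH^{L'}(\lambda_1)$. Mapping back, we find that $x$ vanishes in $ECH^{cL'}(\lambda_k)$. But the differential is zero below action $cL'$, so $x=0$.
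\end{proof}

By the lemma, $ECH(\xi,m[\gamma_i])\ne0$ for all $m\ge0$. So Proposition~\ref{prop:sw} implies that each $[\gamma_i]$ is torsion. Now choose $\Gamma$ with $c_1(\xi)+2\operatorname{PD}(\Gamma)$ torsion. By Proposition~\ref{prop:sw}(b), applied with $\lambda_+=c\lambda_1$ and $\lambda=\lambda_k$ for large $k$, some $\gamma^m$ has class $\Gamma$. Hence $\Gamma$ and $c_1(\xi)$ are torsion. From now on we take $\Gamma=0$. The estimates \eqref{eqn:index} then apply, with constants independent of $k$.

The nullhomologous $m$ form a subgroup of finite index in $\Z^n$. So for large $r$, the number of them in $[0,r]^n$ is at least a positive constant times $r^n$. By Lemma~\ref{lem:inject} and \eqref{eqn:index}, for large $k$ they give linearly independent classes in a range of $O(r^2)$ degrees of $ECH(\xi,0)$. By Proposition~\ref{prop:sw}(a) we get $r^n=O(r^2)$, so $n\le2$.

\subsection{Finding a cylinder}

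Let $P$ be a large integer. Take $k>c_0\sqrt P$, with $c_0$ as in Proposition~\ref{prop:sw}(b). Since $U^P\sigma_P\ne0$, there are nullhomologous generators $\gamma^{m(0)},\ldots,\gamma^{m(P)}$ for $\lambda_k$, of action at most $c_0\sqrt P$, and $U$-curves $C(j)$ from $\gamma^{m(j)}$ to $\gamma^{m(j-1)}$.

The actions strictly increase with $j$, so the $m(j)$ are distinct lattice points in $[0,cc_0\sqrt P]^n$. For large $P$ this forces $n\ge2$. Thus $n=2$.

Call $j\in\{1,\ldots,P\}$ {\em typical\/} if $\int_{C(j)}d\lambda_k<c^{-1}$, and no coordinate of $m(j)$ or $m(j-1)$ lies in $\{0\}\cup E_{\theta_1}\cup E_{\theta_2}$. The first condition fails for at most $cc_0\sqrt P$ values of $j$. The second fails for $o(P)$ values, because the excluded set has density zero and the $m(j)$ are distinct. Both bounds are independent of $k$.

Let $j$ be typical, and write $C(j)=C_0\sqcup C_1$. The curve $C_1$ has ends at both orbits, since otherwise its area would be a positive integer multiple of some $a_i(k)$. If $C_0$ contains $\R\times\gamma_i$, then $e_i\ge2$. If it does not, then by Proposition~\ref{prop:curves}(a) the curve $C_1$ has at least two positive and two negative ends at $\gamma_i$, so $e_i\ge4$. By Proposition~\ref{prop:curves}(c) we get $J_0(C(j))\ge2$, and equality implies that $C_1$ is a cylinder with one end at each orbit.

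On the other hand, \eqref{eqn:index} gives
\[
\sum_{j=1}^PJ_0(C(j))=2P+O(\sqrt P).
\]
If every typical $j$ had $J_0(C(j))\ge3$, then by Proposition~\ref{prop:curves}(b) this sum would be at least $3P-o(P)$. So for large $P$, some typical $j$ has $J_0(C(j))=2$. Lemma~\ref{lem:foliate} now shows that $N\simeq T^2\times I$.

\subsection{Comparing the two directions}

We now know that $M$ is a union of two solid tori whose cores are torsion, so $b_1(M)=0$. Pass to a subsequence along which $a_i(k)\to a_i>0$, and write $a\cdot m=a_1m_1+a_2m_2$.

By Lemma~\ref{lem:inject} and Proposition~\ref{prop:sw}(a), we have $I(m)\to\infty$ as $|m|\to\infty$ through nullhomologous $m$. Suppose that $m,m'$ are nullhomologous and large, and that $I(m)-I(m')=2d>0$. For large $k$, each of $\gamma^m$ and $\gamma^{m'}$ represents the unique nonzero class in its degree. By Lemma~\ref{lem:inject} it follows that $U^d\gamma^m=\gamma^{m'}$ at the chain level. Since $U$ decreases action, $a\cdot m\ge a\cdot m'$.

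Apply this to large multiples of given vectors. By \eqref{eqn:index} and continuity, we find that
\[
Q(m)>Q(m')\quad\Longrightarrow\quad a\cdot m\ge a\cdot m'
\]
for all real $m,m'$ in the positive quadrant. So $Q$ is constant on the segment $a\cdot m=1$; otherwise, slightly shrinking the vector with the larger value would contradict this implication. Hence $Q$ is a multiple of $(a\cdot m)^2$, and the multiple is nonzero because $\phi_1$ is irrational. Therefore
\begin{equation}
\label{eqn:ratio}
\phi_1/\ell_{12}=\ell_{12}/\phi_2=a_1/a_2>0.
\end{equation}

For $v\in H_1(N;\R)$, let $l_i(v)$ be the number of times $v$ winds along the solid torus with core $\gamma_i$. The functions $l_1,l_2$ are linear coordinates on $H_1(N;\R)$. The linking numbers of $v$ with $\gamma_1$ and $\gamma_2$ are $\ell_{12}l_2(v)$ and $\ell_{12}l_1(v)$ respectively.

Let $v_i$ span the direction of the flow on the $i^{th}$ boundary torus. By construction this is also the direction on every concentric torus around $\gamma_i$. So $l_i(v_i)>0$, and
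\[
\phi_1=\ell_{12}\,\frac{l_2(v_1)}{l_1(v_1)},\qquad \phi_2=\ell_{12}\,\frac{l_1(v_2)}{l_2(v_2)}.
\]
By \eqref{eqn:ratio}, both $v_1$ and $v_2$ are positive multiples of the class with coordinates $(a_2,a_1)$. This proves Theorem~\ref{thm:short}.

\section{Level sets of the Bernoulli function}
\label{sec:structure}

From here until \S\ref{sec:two}, $X$ is an Euler field on $Y$ with no closed orbit.

\subsection{The vorticity}

Define the {\em vorticity\/} $Z$ by $\iota_Z\mu=d\lambda$. Equation \eqref{eqn:euler} gives $\mathcal L_Xd\lambda=0$, and hence
\begin{equation}
\label{eqn:commute}
dB=\iota_Z\iota_X\mu,\qquad [X,Z]=0.
\end{equation}
So $X$ and $Z$ both preserve $\mu$ and $B$. The critical set $\Crit$ of $B$ is the set where they are parallel. On $\Crit$ we have $Z=fX$ with $f=\lambda(Z)/\lambda(X)$. Because the two fields commute, $\Crit$ and $f|_{\Crit}$ are invariant under the flow of $X$.

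Each boundary component $S$ is a torus on which $X$ is minimal. So $B$ is constant on $S$. Then \eqref{eqn:euler} gives $d\lambda|_S=0$, so $Z$ is tangent to $S$. Moreover $S$ is either disjoint from $\Crit$, or contained in $\Crit$ with $f|_S$ constant. Modify $f$ away from $\Crit$ so that it is a smooth function on $Y$, locally constant on $\partial Y$.

Call a number {\em admissible\/} for $B$, or for $f$, if it is a regular value of that function and is not attained on $\partial Y$. The admissible numbers form an open dense set. Each component of an admissible level of $B$ is a torus tangent to $X$ and $Z$.

\subsection{Tori in the critical set}

\begin{lemma}
\label{lem:schwartz}
Let $a$ be admissible for $f$, and let $S$ be a component of $f^{-1}(a)$ which meets $\Crit$. Then $S\subset\Crit$, and $S$ is an invariant torus on which $X$ is minimal.
\end{lemma}

\begin{proof}
The set $S\cap\Crit$ is compact, nonempty and invariant under $X$, so $X$ is tangent to $S$ at its points. Project $X|_S$ orthogonally to $TS$. This gives a smooth vector field on the closed surface $S$ whose flow agrees with that of $X$ on $S\cap\Crit$. By Schwartz's theorem \cite{sch}, a minimal set of a $C^2$ flow on a closed connected surface is a zero, a closed orbit, or the whole surface, which is then a torus. For a minimal set in $S\cap\Crit$, only the last case is possible.
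\end{proof}

\subsection{The regular part of a critical level}

The fields $X$ and $Z$ generate an action of $\R^2$ on $Y$. By \eqref{eqn:commute}, its orbits in $Y\setminus\Crit$ are the components of the level sets of $B|_{Y\setminus\Crit}$. We call them {\em leaves}. Each leaf is a torus, a cylinder or a plane, and is properly embedded in $Y\setminus\Crit$. A compact subset of $Y\setminus\Crit$ meets only finitely many leaves in a given level set.

\begin{lemma}
\label{lem:level}
Let $K$ be a compact connected $\R^2$-invariant set on which $B$ is constant, and suppose that $K$ meets $\Crit$. Then:
\begin{description}
\item{(a)} $K$ contains no compact leaf, and every $X$-invariant probability measure on $K$ is supported in $\Crit$.
\item{(b)} $f(K\cap\Crit)$ is connected.
\end{description}
\end{lemma}

\begin{proof}
(a) A compact leaf in $K$ would be open and closed in $K$, which is impossible. On a plane or a cylinder, $X$ acts by translations and has no closed orbit, so no point of such a leaf is recurrent. The second assertion now follows from Poincar\'e recurrence.

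(b) We first show that for each leaf $F\subset K$, the function $f$ maps the limit set $\overline F\setminus F\subset\Crit$ to a connected set. If $F$ is a plane, the limit set is itself connected.

If $F$ is a cylinder, there is $(p,q)\neq(0,0)$ such that the time one flow of $pX+qZ$ fixes $\overline F$ pointwise. At $x\in\overline F\cap\Crit$, this is the flow of $X$ for time $p+qf(x)$. Since $X$ has no closed orbit, $p+qf(x)=0$. So $q\ne0$, and $f$ takes the single value $-p/q$ at both ends of $F$.

Now suppose that $f|_{K\cap\Crit}$ omits a value $a$ but takes values on both sides of it. Let $\Crit_-$ and $\Crit_+$ be the parts of $K\cap\Crit$ where $f<a$ and $f>a$. Let $K_\pm$ be the union of $\Crit_\pm$ with those leaves in $K$ whose limit sets lie in $\Crit_\pm$. By the above, $K=K_-\sqcup K_+$.

Choose open neighborhoods $O_\pm$ of $\Crit_\pm$ with disjoint closures. Only finitely many leaves meet $K\setminus(O_-\cup O_+)$, and every other leaf in $K_\pm$ lies in $O_\pm$. So the closure of $K_\pm$ misses $\Crit_\mp$. It also misses the leaves in $K_\mp$, since these are open in $K$. Thus $K_-$ and $K_+$ are both closed, contradicting connectedness.
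\end{proof}

\section{Closed orbits of Euler fields}
\label{sec:proof}

Let $N$ be a compact connected manifold carrying an Euler field with no closed orbit. Call $N$ {\em standard\/} if either it is a $T^2$-bundle over $S^1$ with monodromy of trace $2$, or it is $T^2\times I$ and the flows on the two boundary tori have the same direction.

To prove Theorem~\ref{thm:main}, it suffices to cut $Y$ along finitely many disjoint invariant tori into standard pieces. Indeed, if the pieces have boundary, they form a chain or a cycle of copies of $T^2\times I$. A chain gives $T^2\times I$. A cycle gives a $T^2$-bundle whose monodromy preserves a ray, hence has positive eigenvalues, hence has trace at least $2$.

We give two criteria for being standard, and then construct the pieces.

\subsection{Pieces with a cross section}

\begin{lemma}
\label{lem:fibered}
If $N$ has a closed $1$-form $\eta$ with $\eta(X)>0$, then $N$ is standard.
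\end{lemma}

\begin{proof}
After perturbing and rescaling, $\eta$ represents a primitive integral class. It then defines a fibration $N\to S^1$ with connected fiber $F$ transverse to $X$. The return map $\varphi$ preserves the area form $\iota_X\mu$ and has no periodic point. So all of its iterates have Lefschetz number zero, which means that
\[
\prod_{i=0}^2\det\big(1-t\varphi_*|_{H_i(F)}\big)^{(-1)^i}=1.
\]
Comparing degrees gives $\chi(F)=0$.

If $F$ is a torus, the formula shows that the trace of $\varphi_*$ on $H_1(F)$ is $2$. If $F$ is an annulus, it shows that $\varphi$ acts trivially on $H_1(F)$, so $N\simeq T^2\times I$. By the Poincar\'e--Birkhoff theorem, a lift of $\varphi$ has the same rotation number on the two boundary circles. So the two directions agree.
\end{proof}

\subsection{Pieces with a contact form}

\begin{lemma}
\label{lem:contact}
Suppose that $\lambda(Z)>0$ on $N$, and that every compact leaf in the interior of $N$ separates $N$. Then $N$ is standard.
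\end{lemma}

\begin{proof}
The form $\lambda$ is a contact form, with Reeb field $Z/\lambda(Z)$. We construct a sequence as in Theorem~\ref{thm:short}, in three steps.

{\em Step 1.\/} Let $\mathcal R\subset N$ be the union of the compact leaves. It is open, and each of its components is the product of $T^2$ with an interval, on which $B$ is a coordinate. As in Arnold's structure theorem \cite{ak}, the period lattices of the $\R^2$-action define a $T^2$-action on each component. Its generators have the form $p(B)X+q(B)Z$, so it preserves $X$, $Z$ and $\mu$, and hence $d\lambda$.

Let $\overline\lambda$ be the average of $\lambda$ under this action. The form $\overline\lambda-\lambda$ is closed. It has no periods, because $\lambda$ restricts to a closed form on each leaf. So $\overline\lambda=\lambda+du$ for a function $u$ on $\mathcal R$. Put
\[
h=\overline\lambda(X),\qquad g=\overline\lambda(Z).
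\]
These are the leafwise averages of $\lambda(X)$ and $\lambda(Z)$, so they are bounded above and below by positive constants.

For $\tau\in[0,1]$, let $V_\tau=(1-\tau)X+\tau Z$. These fields have no zeros, since $\lambda$ is positive on them. Given $L$, let $\mathcal P_L$ be the set of points which lie on a closed orbit of period at most $L$ of some $V_\tau$. This set is compact and $\R^2$-invariant. It misses $\Crit$, where each $V_\tau$ is a positive multiple of $X$. Since leaves are closed in $N\setminus\Crit$, every leaf in $\mathcal P_L$ is compact. Thus $\mathcal P_L\subset\mathcal R$.

{\em Step 2.\/} Choose functions $\chi,\chi_1:N\to[0,1]$, with compact support in $\mathcal R$ and constant on leaves. We require that $\chi=1$ near $\mathcal P_L\cup(\partial N\cap\mathcal R)$, and that $\chi_1=1$ near the support of $\chi$.

The form $(\chi/h)\,dB$ is closed. Its integral over a loop is a weighted integral of the intersection numbers of the loop with the compact leaves, and these vanish by hypothesis. So there is a function $G$, vanishing at a fixed base point, with
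\[
dG=-\frac{\chi}{h}\,dB.
\]
Since $|dG|\le|dB|/\min\lambda(X)$, the function $G$ is bounded independently of $L$.

Let $\lambda'=\lambda+d(\chi_1u)$. Then $\lambda'(Z)=(1-\chi_1)\lambda(Z)+\chi_1g$, which is bounded above and below by positive constants independent of $L$. So the forms $\lambda^s=\lambda+s\,d(\chi_1u)$ for $0\le s\le1$ are all contact forms. Integrating the vector fields $-\chi_1u\,Z/\lambda^s(Z)$ gives a diffeomorphism $\psi$, isotopic to the identity, with $\psi^*\lambda'=\lambda$. It preserves $G$, so it conjugates the Reeb flows of $e^G\lambda$ and $e^G\lambda'$.

{\em Step 3.\/} Near the support of $\chi$ we have $\lambda'=\overline\lambda$, and \eqref{eqn:commute} gives
\[
dB\wedge\overline\lambda=h\,\iota_Z\mu-g\,\iota_X\mu.
\]
Therefore on all of $N$,
\[
d(e^G\lambda')=e^G\iota_W\mu,\qquad W=(1-\chi)Z+\chi\frac ghX.
\]
So the Reeb field of $e^G\lambda'$ is $e^{-G}W/\lambda'(Z)$. Along each of its orbits, it is a positive multiple of a single $V_\tau$, by a factor bounded independently of $L$.

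Given $k$, we can thus choose $L$ so large that any Reeb orbit of period at most $k$ lies in $\mathcal P_L$. But $\chi=1$ on $\mathcal P_L$, so such an orbit would be a closed orbit of $X$. Hence $\lambda_k=e^G\lambda$ has no Reeb orbit of period at most $k$.

Near a boundary component in $\Crit$ we have $dG=0$. Near any other boundary component we have $dG=-dB/h$. Neither formula depends on $k$, so $\lambda_k/\lambda_1$ is locally constant near $\partial N$. On $\partial N$ the field $W$ is a positive multiple of $X$, so the boundary Reeb flows have the same directions as $X$. Theorem~\ref{thm:short} now shows that $N$ is standard.
\end{proof}

\subsection{Cutting along tori}

Choose increasing sequences of finite sets $\mathcal B_j$ and $\mathcal A_j$ of admissible numbers, for $B$ and $f$ respectively, such that each sequence has dense union. Let $\mathcal T_j$ consist of all components of $B^{-1}(\mathcal B_j)$, together with those components of $f^{-1}(\mathcal A_j)$ that meet $\Crit$. By Lemma~\ref{lem:schwartz}, this is a finite family of disjoint tori tangent to $X$ and $Z$. A {\em piece of stage $j$\/} is a component of $Y$ cut open along $\mathcal T_j$.

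We claim that at some stage all pieces are standard. Suppose not. Then we can choose pieces $N_j$ of stage $j$, with nested interiors, such that each $N_j$ contains nonstandard pieces of infinitely many stages. We will reach a contradiction by showing that for some $j$, all later pieces in $N_j$ are standard.

The images of $H_1(N_j;\R)$ in $H_1(Y;\R)$ decrease with $j$. After discarding finitely many stages, we may assume that they are all equal. Then:
\begin{description}
\item{(*)} Any torus in the interior of $N_1$ which is disjoint from the interior of some $N_j$ separates $N_1$.
\end{description}
Indeed, such a torus has intersection number zero with all loops in $N_j$, and hence with all loops in $N_1$.

In particular, the later cutting tori separate $N_1$. So the $N_j$ form a decreasing sequence of compact connected submanifolds of $N_1$. Let
\[
K=\bigcap_jN_j.
\]
This set is compact, connected and $\R^2$-invariant. Since $\bigcup_j\mathcal B_j$ is dense, $B$ is constant on $K$.

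Suppose first that $K$ misses $\Crit$. Then $K$ is a compact leaf. For large $j$, every later piece in $N_j$ is a copy of $T^2\times I$ foliated by leaves. The direction of $X$ on these leaves varies continuously and is always irrational, so it is constant. These pieces are therefore standard.

From now on we assume that $K$ meets $\Crit$.

\begin{lemma}
\label{lem:constant}
The function $f$ is constant on $K\cap\Crit$.
\end{lemma}

\begin{proof}
Otherwise, by Lemma~\ref{lem:level}(b), the set $f(K\cap\Crit)$ contains a nontrivial closed interval $A$ of admissible numbers disjoint from $\mathcal A_1$. The set $f^{-1}(A)$ is a finite union of products $S\times A$. For each $a\in A$, one of the surfaces $S\times\{a\}$ meets $K\cap\Crit$. By Lemma~\ref{lem:schwartz} it is a minimal set, so it is contained in $K$.

Thus the finitely many closed sets $\{a\in A: S\times\{a\}\subset K\}$ cover $A$. One of them contains an open interval, and this interval contains an element of some $\mathcal A_j$. So $K$ contains a neighborhood of a torus in $\mathcal T_j$. But by (*), $N_j$ lies on one side of that torus.
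\end{proof}

\subsection{The case where $f$ is nonzero}

Suppose that the constant in Lemma~\ref{lem:constant} is not zero. Replacing $\mu$ by $-\mu$ reverses $Z$, so we may assume that the constant is positive.

By Lemma~\ref{lem:level}(a), the function $\lambda(Z)$ has positive integral against every $X$-invariant probability measure on $K$. So for large $T$, its time $T$ average along the flow $\varphi_t$ of $X$ is positive on all of $K$. Replace $\lambda$ by
\[
\frac1T\int_0^T\varphi_t^*\lambda\,dt.
\]
This does not change $d\lambda$, and it replaces $\lambda(X)$ and $\lambda(Z)$ by their time averages. Thus \eqref{eqn:euler} still holds, and now $\lambda(Z)>0$ on $N_j$ for some $j$.

Every compact leaf in the interior of $N_1$ misses $K$, by Lemma~\ref{lem:level}(a). So it misses some $N_i$, and by (*) it separates $N_1$. It therefore separates any later piece that contains it in its interior. By Lemma~\ref{lem:contact}, all later pieces in $N_j$ are standard.

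\subsection{The case where $f$ is zero}

In the remaining case, $d\lambda$ vanishes at every point of $K\cap\Crit$. The set $K\setminus\Crit$ is contained in a surface, so it has measure zero. Hence
\begin{equation}
\label{eqn:L4}
\lim_{j\to\infty}\|d\lambda\|_{L^4(N_j)}=0.
\end{equation}
We use this to approximate $\lambda$ by a closed form on $N_j$, adapting \cite[\S\S5.5, 5.6]{ht}.

Let $\widehat N$ be the double of $N_1$, or $N_1$ itself if it is closed, and fix a metric on $\widehat N$. Let $\zeta_j$ be the bounded $2$-form equal to $d\lambda$ on $N_j$ and to zero elsewhere. Since $d\lambda$ restricts to zero on $\partial N_j$, the form $\zeta_j$ is closed as a current. Its cohomology class lies in
\[
\mathcal V_j=\ker\big(H^2(\widehat N;\R)\to H^2(N_j;\R)\big).
\]
These spaces increase with $j$, so they are constant for $j\ge j_0$. Fix closed forms $\omega_1,\ldots,\omega_r$ which represent a basis of $\mathcal V_{j_0}$ and vanish on $N_{j_0}$.

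For $j\ge j_0$ there are numbers $q_{ij}$ such that $\zeta_j-\sum_iq_{ij}\omega_i$ is exact. By \eqref{eqn:L4}, the $q_{ij}$ tend to zero, and so does the $L^4$ norm of this exact form. Let $\nu_j$ be its coexact primitive. By elliptic estimates, $\nu_j\to0$ in $W^{1,4}$, and hence in $C^0$. In the interior of $N_j$, the form $\nu_j$ is smooth and $d\nu_j=d\lambda$.

For large $j$, the form $\lambda-\nu_j$ is therefore continuous on $N_j$ and positive on $X$, and it is smooth and closed in the interior. Pull it back by an embedding of $N_j$ into its own interior which is $C^1$-close to the identity. The result is a smooth closed $1$-form on $N_j$ which is positive on $X$. By Lemma~\ref{lem:fibered}, all later pieces in $N_j$ are standard.

We have reached a contradiction in every case, and Theorem~\ref{thm:main} is proved.

\subsection{The theorem on two orbits}
\label{sec:two}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
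Let $X$ be an Euler field on a rational homology sphere $Y$. If $B$ is constant, then $Z=fX$ everywhere and $f$ is a first integral. If $f$ is also constant, it is nonzero, since otherwise $\lambda$ would be exact and nowhere zero. In that case $X$ is proportional to the Reeb field of the contact form $\lambda$, which has at least two embedded orbits by \cite{ch}.

In all other cases $X$ has a nonconstant first integral. Let $S$ be a component of a regular level. It is a torus on which $X$ preserves an area form, so either all orbits on $S$ are closed or none is. In the first case we are done. In the second, $S$ cuts $Y$ into two manifolds, each with exactly one boundary component. By Theorem~\ref{thm:main}, each of them contains a closed orbit, which must lie in its interior.
\end{proof}

\end{document}
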